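\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\def\RR{{\mathbb R}}
\def\ML{{\cal ML}}
\def\qed{\hfill{\bf q.e.d.}\medskip}

\begin{document}

\begin{center}
{\Large Quantum measured laminations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every surface with holes, we extend the geodesic length operators of the
quantum Teichm\"uller space to a continuous family of positive self-adjoint
operators indexed by measured laminations. This quantizes Thurston's boundary
and the earthquake flows, and solves a problem of Chekhov and Penner.
\end{abstract}

\section{Introduction}

The aim of this paper is to carry Thurston's theory of measured laminations over
to the quantum Teichm\"uller space. Chekhov and Fock~\cite{CF} and
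Kashaev~\cite{K1} associated a Hilbert space to a surface $S$ with holes. In this
space the shear coordinates become self-adjoint operators and the mapping class
group acts projectively. The motivation in \cite{CF} was gravity in 2+1
dimensions, whose geometric observables are the lengths of geodesics.
Classically, the lengths of simple closed geodesics are a dense part of a larger
family, since length extends continuously to the space $\ML$ of compactly
supported measured laminations~\cite{Ke}. The rays of $\ML$ form Thurston's
boundary of the Teichm\"uller space, and the Hamiltonian flows of these lengths
are the earthquakes. Both the pseudo-Anosov mapping classes and the spacetimes of
(2+1)D gravity~\cite{Mess} are described in these terms.

Chekhov and Penner~\cite{CP} asked for the quantum counterpart: when simple
closed curves converge to a projective lamination, do their normalized length
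operators converge? They answered the question for the once-punctured torus. As
far as we know, the general case has remained open. Other work on length
operators \cite{CF2,K2,T,Kim,SS} concerns closed curves. The difficulty is that
the trace operator of a long curve is a Laurent polynomial of growing degree in
noncommuting unbounded operators, and one needs its logarithm. Its coefficients
need not be positive at $q=e^{\pi i\hbar}$, and the classical convexity
argument~\cite{Fock} has no evident analogue.

We solve the problem for all surfaces with holes, all real hole lengths and all
$\hbar>0$. To each $\lambda\in\ML$ we assign a self-adjoint operator
$\ell_\lambda$, such that the {\em quantum earthquake} $e^{it\ell_\lambda}$ is
strongly continuous in $\lambda$. For $\lambda\ne0$ the operator is positive and
has no kernel. It determines $\lambda$, and it respects the symmetry
$\hbar\leftrightarrow1/\hbar$. Consequently, Thurston's sphere is exactly the
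closure of the set of normalized length operators. Also, in every quantum state a
pseudo-Anosov class stretches curves at precisely the classical rate.

The paper is organized as follows. In Sec.~2 we quantize the segments that arcs
cut out on a horocycle. In Sec.~3 we write $e^{it\ell_\gamma/2}$ for a closed
curve $\gamma$ as an ordered product, with one factor for each crossing of
$\gamma$ with a fixed ray. In Sec.~4 we state the main theorem and prove it by
passing to the limit in this product.

The main ingredient is that the horocycle segments are positive operators which
add as quadratic forms. This bounds all the factors of the product at once,
however long the curve is (Sec.~4.1).

Several of our tools have known origins. Horocycle segments and lengths of arcs
are Penner's $h$-lengths and $\lambda$-lengths~\cite{Pe}. Quantum versions of
them, and of the variable conjugate to a hole length, appear in \cite{Mu,GS,SS}.
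The idea of ordering simple geodesics along a horocycle is McShane's~\cite{McS},
and shortening the ray is a form of Rauzy induction~\cite{Ra}.
Lemma~\ref{sum} is a version of a formula of Faddeev and
Woronowicz~\cite{Fa,W}, and Lemma~\ref{chain} uses Hatcher's surgery~\cite{Ha}.
For standard facts on laminations see~\cite{PH}.

\section{Quantum Teichm\"uller space. Horocycle description.}

Let $S$ be an oriented surface of negative Euler characteristic with $s\ge1$
holes, other than a pair of pants. For topological purposes we give $S$ an
auxiliary complete hyperbolic metric in which the holes are cusps. An {\em arc}
is a simple geodesic with both ends in cusps. Two arcs are {\em compatible} if
they are disjoint or equal. We use ideal triangulations, which are dual to the
fat graphs of \cite{CF}. Any two triangulations are joined by flips that keep
their common arcs~\cite{Ha}. The relations between flips are generated by the
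involution, square and pentagon relations \cite[Theorem~1]{CF}.

We recall the construction of \cite[Theorem~4, Corollary~1]{CF}; see also
\cite{Go} for the operator form of the pentagon relation. Fix real numbers
$l_1,\dots,l_s$. Each triangulation $\Gamma$ gives an irreducible Weyl system of
self-adjoint operators $Z_e$, one for each edge, in one and the same space
$H=L^2(\RR^\nu)$. The sum of the $Z_e$ over the edge ends at the $i$th hole is
$l_i$.

Lift an edge to the diagonal $\infty v$ of a quadrilateral with vertices $\infty$
and $u<v<w$, and put $Z=Z_{\infty v}$. Let $\delta_{xy}(e)$ be $1$ if the
geodesic $xy$ projects to $e$, and $0$ otherwise. Then
\begin{equation}\label{comm}
[Z_e,Z]=2\pi i\hbar\,(\delta_{\infty u}+\delta_{vw}-\delta_{uv}-\delta_{\infty w})(e).
\end{equation}
The flip of this edge assigns $-Z$ to the new diagonal and replaces each other
$Z_e$ by
\begin{equation}\label{flip}
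Z_e+(\delta_{\infty u}+\delta_{vw})(e)\,\phi(Z)-(\delta_{uv}+\delta_{\infty w})(e)\,\phi(-Z).
\end{equation}
Other sign conventions differ by a reflection or by complex conjugation. A
mapping class $f$ preserving the hole lengths acts by a unitary operator
$\rho(f)$, which conjugates the system of $\Gamma$ to that of $f\Gamma$.

The function $\phi=\phi^\hbar$ is real on $\RR$ and holomorphic for
$|{\rm Im}\,z|<\pi(1+\hbar)$. In every smaller strip it decays exponentially as
${\rm Re}\,z\to-\infty$. It satisfies
\begin{equation}\label{phi}
\phi(z)-\phi(-z)=z,\qquad
\phi(z+i\pi\hbar)-\phi(z-i\pi\hbar)=\frac{2\pi i\hbar}{1+e^{-z}}.
\end{equation}
Put $F(z)=\exp\bigl(\frac1{2\pi i\hbar}\int_{-\infty}^z\phi\bigr)$. The operator
$F(Z)$ is unitary, and
\begin{equation}\label{conj}
F(Z)^{-1}XF(Z)=X+k\phi(Z)\qquad\mbox{if }[X,Z]=2\pi i\hbar k.
\end{equation}
It preserves the ordinary Schwartz space, on which we read all additive
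identities.

Single out one hole $p$ and let its length $l$ vary. In an initial triangulation
we take $Z_e=Z_e^0+c_el$ with suitable constants $c_e$, acting in
$\widehat H=L^2(\RR,dl;H)$. Call an operator {\em linear} in this triangulation
if it is a real combination of $1$ and the coordinates and momenta of
$\widehat H$, including $l$ and $i\partial_l$. Let ${\cal G}_\Gamma$ be the span
of the Hermite functions. We transport both notions to other triangulations by
the operators $F(Z)^{-1}$, along chosen sequences of flips.

Let $\cal E$ be the space of continuous functions $\RR\to H$ vanishing at
infinity, with the norm $\|\psi\|_\infty=\sup_l\|\psi(l)\|$. Each
${\cal G}_\Gamma$ is dense in $\cal E$. If $X$ is linear in $\Gamma$, then
$e^{iX}$ is a shift of $l$ followed by a strongly continuous family of unitary
operators in $H$. Hence $e^{iX}$ is an isometry of $\cal E$, and it is strongly
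continuous in $X$.

Lift $p$ to the point $\infty$, with the stabilizer generated by $z\mapsto z+1$.
A point $u\in\RR$ is an {\em end} if the vertical geodesic $\infty u$ projects to
an arc. Ends are compatible if their arcs are. A {\em corner} of $\Gamma$ is an
interval $\sigma=(u,v)$ between two consecutive ends of $\Gamma$.

\begin{prop}\label{corners}
One can assign an operator $D(\sigma)$ to each corner, linear in every
triangulation having this corner, so that the following hold.

\noindent{\bf P.1} For adjacent corners, $D(v,w)-D(u,v)=Z_{\infty v}$. In
particular, $D(\sigma+1)=D(\sigma)+l$.

\noindent{\bf P.2} If the edge $\infty v$ is flipped, then
$D(u,w)=D(u,v)+\phi(Z_{\infty v})$.

\noindent{\bf P.3}
$[D(u,v),Z_e]=2\pi i\hbar\,(\delta_{\infty u}+\delta_{\infty v}-\delta_{uv})(e)$.

\noindent{\bf P.4} $[D(\sigma),l]=4\pi i\hbar$. Let a corner $\sigma'$ of the
same triangulation lie strictly between $\sigma$ and $\sigma+1$. Then
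$[D(\sigma),D(\sigma')]$ is $2\pi i\hbar$ if the two corners belong to different
triangles on $S$, and is $0$ or $4\pi i\hbar$ otherwise.
\end{prop}

\noindent{\bf Proof.} Give the sides of the triangle of $\sigma$ the signs
$+,+,-$, as in {\bf P.3}. The two signs at $\sigma$ add up to $2$, and at the
other two vertices they add up to $0$. So the right-hand side of {\bf P.3} sums
to zero around each hole other than $p$. Therefore, for one corner of the initial
triangulation, there is a linear operator satisfying {\bf P.3}. Define the
operators of the other corners by {\bf P.1}. They satisfy {\bf P.3} by
(\ref{comm}).

Under a flip, two corners may merge, and we then use {\bf P.2}. A corner may
split, and we then use {\bf P.2} backwards together with {\bf P.1}. The remaining
corners keep their operators. In a merger, the corner next to $\infty u$ gains
$\phi(Z)$, and the corner next to $\infty w$ gains $\phi(Z)-Z=\phi(-Z)$.
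Comparison with (\ref{flip}) shows that {\bf P.1} is preserved.

By (\ref{conj}), conjugation by $F(Z)$ takes $D(u,v)$ to $D(u,w)$, and takes
$Z_e+(\delta_{uv}+\delta_{\infty w})(e)Z$ to the new $Z_e$. It follows that
{\bf P.3} for $(u,v)$ before the flip is equivalent to {\bf P.3} for $(u,w)$
after it. The operators of untouched corners commute with $Z$. Thus linearity and
{\bf P.3} are preserved too.

We must check the relations between flips. A corner outside the lifts of the
polygons involved does not change. The leftmost corner of such a lift receives
the same increments as this lift gives to the variable on its left side. These
increments add up to zero by \cite[Sec.~4.2]{CF}. By {\bf P.1}, all the operators
return to their values. Two triangulations with a common corner are joined by
flips that do not touch it, so $D(\sigma)$ depends only on $\sigma$.

For {\bf P.4}, sum {\bf P.3} over the edge ends between $\sigma$ and $\sigma'$.
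The right side of $\sigma$ contributes $1$, and each intermediate corner
contributes $0$. The left side of $\sigma'$ contributes $\pm1$ if $\sigma'$ lies
in the triangle of $\sigma$, and $0$ otherwise. For $\sigma'=\sigma+1$ it
contributes~$1$. \qed

For a positive self-adjoint operator $T$ we write
$T[\psi]=\|T^{1/2}\psi\|^2\in[0,\infty]$. Inequalities between positive
operators, and the sum $\dotplus$, refer to these quadratic forms. Passing to
inverses reverses an inequality.

\begin{lemma}\label{sum}
Let $X$ and $Z$ be linear in the same triangulation, either in $\widehat H$ or in
$H$.

\noindent{\rm(i)} Suppose that $e^X[\psi]$ and $e^{X+Z}[\psi]$ are finite. For
$0\le\theta\le1$, the vectors $e^{(X+\theta Z)/2}\psi$ and
$e^{\theta Z/2}e^{X/2}\psi$ differ by a constant phase. In particular,
$\log e^X[\psi]$ is convex in~$X$.

\noindent{\rm(ii)} If $[X,Z]=2\pi i\hbar$, then
$e^X\dotplus e^{X+Z}=e^{X+\phi(Z)}$.
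\end{lemma}

\noindent{\bf Proof.} The commuting case is clear. Otherwise take $Z=z$ and
$X=2i\kappa\,\partial_z$, acting on vector-valued functions. The domain of
$e^{X/2}$ is the Hardy space of the strip between $\RR$ and $\RR+i\kappa$, and
$e^{X/2}\psi(z)=\psi(z+i\kappa)$. Also $X+\theta Z=G^{-\theta}XG^\theta$, where
$G=e^{z^2/4i\kappa}$ and $|G(x+iy)|=e^{xy/2\kappa}$. This gives (i).

In (ii) we have $\kappa=\pi\hbar$. By (\ref{phi}), $F(z)F(-z)$ is a constant
multiple of $G(z)$, so $|F|$ is comparable to $1+|G|$ in the strip. The two forms
therefore have the same domain. They are equal because (\ref{phi}) gives
$|F(x+i\pi\hbar)|^2=1+e^x$. \qed

\noindent{\bf Definition.} For compatible ends $u<v$, choose a triangulation
containing both. The {\em horocycle segment} $h(u,v)$ is the form sum of the
operators $e^{D(\sigma)}$ over its corners $\sigma\subset(u,v)$.

\medskip
By {\bf P.2} and Lemma~\ref{sum}, $h(u,v)$ does not depend on the triangulation.
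The next lemma lets us compare ends that are not compatible.

\begin{lemma}\label{chain}
Any two ends $u<v$ are joined by an increasing finite sequence of ends in which
neighbours are compatible. If $u$ and $v$ are compatible with an arc $b$, all the
terms can be chosen compatible with $b$.
\end{lemma}

\noindent{\bf Proof.} Suppose that the arcs $\beta$ of $u$ and $\alpha$ of $v$
cross. Descend along $\infty v$ to the first lift of $\beta$, and follow this
lift to its left endpoint $u'$. Then $u\le u'<v$, because lifts of $\beta$ do not
cross each other. This path projects to an embedded one. It can be pushed off
$\beta$ and $b$, and it crosses $\alpha$ fewer times than $\beta$ does. So $u'$
is an end compatible with $u$ and $b$, and $u'>u$. We conclude by induction on
the number of crossings. \qed

Inequalities of forms can be localized in $l$. Let $T$ be injective and positive,
with $e^{itl}Te^{-itl}=e^{\kappa t}T$. Call the function
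$l\mapsto\|(T^{1/2}\psi)(l)\|^2$ the {\em density} of $T$ in $\psi$. For
operators with the same $\kappa$, {\em form sums and inequalities hold for the
densities almost everywhere}. Indeed, if $T=T_1\dotplus T_2$, the isometry
$T^{1/2}\psi\mapsto(T_1^{1/2}\psi,T_2^{1/2}\psi)$ commutes with $e^{itl}$, and so
with all bounded functions of $l$. If $T_1\le T$, the same is true of the
contraction $T^{1/2}\psi\mapsto T_1^{1/2}\psi$. By {\bf P.4}, this applies to the
operators $h(u,v)$, and also to their inverses.

A {\em loop} is an arc with both ends at $p$. Place the origin of $\RR$ at a
point that is not a cusp. A loop $\alpha$ then has two ends in $(0,1)$. Take a
triangle adjacent to $\alpha$, let $\sigma,\sigma'$ be its corners next to these
two ends, and put
\begin{equation}\label{A}
A_\alpha=\tfrac12\bigl(l-D(\sigma)-D(\sigma')\bigr).
\end{equation}
Passing to the other side of $\alpha$ changes the two operators $D$ by $Z_\alpha$
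and $-Z_\alpha$. A flip of another side of the triangle adds $\phi(\pm Z)$ to one
of them and subtracts it from the other. So $A_\alpha$ depends only on $\alpha$.

\begin{prop}\label{bounds}
Let $\Gamma$ be a triangulation and $\psi\in{\cal G}_\Gamma$.

\noindent{\bf P.5} For a loop $\alpha$ of $\Gamma$ we have
$[A_\alpha,l]=-4\pi i\hbar$, and $[A_\alpha,Z_e]=0$ for $e\ne\alpha$. If $(u,v)$
is a corner of $\Gamma$ and both ends of $\alpha$ in $(0,1)$ lie in $[v,u+1]$,
then $A_\alpha$ commutes with $D(u,v)$.

\noindent{\bf P.6} As $u<v\le u+1$ range over all compatible ends in a bounded
set, the densities of $h(u,v)$ in $\psi$ are dominated by one bounded integrable
function.

\noindent{\bf P.7} $e^{-A_{\alpha_n}}[\psi]\to0$ for every sequence of distinct
loops $\alpha_n$.
\end{prop}

\noindent{\bf Proof.} Property {\bf P.5} follows from {\bf P.3} and {\bf P.4}.
For its last assertion, use in (\ref{A}) a triangle other than that of $(u,v)$.
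This is possible because a loop borders two different triangles.

Let $m(u,v)$ be the density of $h(u,v)$ in $\psi$. It is integrable for the
corners of $\Gamma$. By additivity under flips, it is then integrable for all
corners. Lemma~\ref{sum}(i) gives $m(u+1,v+1)=e^l\,m(u,v)$. Put $W(u)=m(u,u+1)$.
For compatible ends $u<v$ we obtain
\begin{equation}\label{W}
W(v)-W(u)=(e^l-1)\,m(u,v).
\end{equation}
By Lemma~\ref{chain}, for almost every $l$ the function $W$ is monotone on the
set of {\em all\/} ends. So $m(u,v)\le W(u)\le W(u_0)+W(u_1)$, where $u_0,u_1$
are ends of $\Gamma$ on the two sides of the bounded set. This proves {\bf P.6}.

For {\bf P.7}, let $u_n\in(0,1)$ be an end of $\alpha_n$. It suffices to treat
strictly monotone sequences $u_n$. Lemma~\ref{chain} gives an end $v_n$
compatible with $u_n$, with $u_n<v_n\le\max(u_{n-1},u_{n+1})$. By monotonicity,
$W(v_n)-W(u_n)\to0$ almost everywhere. Hence $h(u_n,v_n)[\psi]\to0$, by (\ref{W})
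and {\bf P.6}. Take a triangulation containing $u_n$ and $v_n$, and use in
(\ref{A}) the corner $\sigma$ to the right of $u_n$. Lemma~\ref{sum}(i) and
{\bf P.6} give
$$
\bigl(e^{-A_{\alpha_n}}[\psi]\bigr)^2\le
e^{D(\sigma)}[\psi]\;e^{D(\sigma'-1)}[\psi]\to0.\eqno{\bf q.e.d.}
$$

\section{Length operators. Loop description.}

Let $\gamma$ be a simple closed geodesic. A {\em stem} of $\gamma$ is an embedded
path from a hole to $\gamma$ that meets $\gamma$ only at its endpoint. We take
this hole as $p$. Going along the stem, around $\gamma$ and back gives a loop
$b$.

Lift the stem so that it starts at $\infty$. It ends on a lift $\gamma_-\gamma_+$
of $\gamma$, where $\gamma_-<\gamma_+$. Let $g$ be the primitive deck
transformation along this axis towards $\gamma_+$. The points
$b_\pm=g^{\pm1}\infty$ are ends of $b$, and $b_-<\gamma_-<\gamma_+<b_+$. We place
the origin in $(b_-,b_+)$.

An end in $(b_-,b_+)$ that is compatible with $b$ lies in $(\gamma_-,\gamma_+)$.
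Otherwise its vertical geodesic would cross one of the lifts $g^j(\infty b_+)$,
or its own $g$-translate. In particular, $b$ has no end in $(b_-,b_+)$, so
$b_+\le b_-+1$.

Take a triangulation containing $b$. Let $\sigma_0,\dots,\sigma_d$ be its corners
in $(b_-,b_+)$, and let $Z_1,\dots,Z_d$ be the variables of the edges between
them. If $\sigma_0=(b_-,u)$, then $\sigma_d=(gu,b_+)$ belongs to the same
triangle on $S$, and $d\ge2$. By (\ref{A}),
$A_b=-\frac12(D(\sigma_0)+D(\sigma_d))$. Hence
\begin{equation}\label{X}
X_j:=D(\sigma_j)+A_b=Z_1+\dots+Z_j-\tfrac12(Z_1+\dots+Z_d).
\end{equation}
Classically, $\sum_je^{X_j}$ is the trace of the holonomy along $\gamma$.

\medskip
\noindent{\bf Definition.} The {\em length operator} $\ell_\gamma\ge0$ is given
by
\begin{equation}\label{L}
2\cosh(\ell_\gamma/2)=L:=e^{X_0}\dotplus\dots\dotplus e^{X_d}.
\end{equation}
This makes sense because $X_d=-X_0$, so that $L\ge2$.

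\medskip
The $X_j$ involve only the variables $Z_e$, so they act in $H$ for each value of
$l$. Under flips that keep $b$, they obey the same rules as the $D(\sigma_j)$. By
Lemma~\ref{sum}, the operator $L$ does not depend on the triangulation containing
$b$. The same holds for the partial sums $L(v,w)$ over the corners between two
ends.

By {\bf P.5}, $A_b$ commutes with all the $X_j$. Hence
\begin{equation}\label{hL}
h(b_-,b_+)=e^{-A_b}L .
\end{equation}
Moreover, the group $e^{itA_b}$ identifies the operators $L$ for different values
of $l$ by a continuous family of unitaries. So $e^{it\ell_\gamma}$ is an isometry
of $\cal E$.

Call $\gamma$ {\em accessible} if it has stems on both sides. Weighted accessible
curves are dense in $\ML$.

\begin{lemma}\label{stem}
For an accessible curve, $\ell_\gamma$ does not depend on the stem.
\end{lemma}

\noindent{\bf Proof.} Two disjoint stems on opposite sides give loops that bound
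an annulus around $\gamma$. A triangulation containing both loops cuts the
annulus into two triangles. Both stems then give
$$
L=e^{-(Z_1+Z_2)/2}\dotplus e^{(Z_1-Z_2)/2}\dotplus e^{(Z_1+Z_2)/2},
$$
which is the usual trace operator of \cite{CF2,K2,T}. By surgery at the first
crossing, any two stems are joined by a sequence of stems with disjoint
neighbours. If two neighbours lie on the same side, we insert a stem from the
other side that is disjoint from both. It exists because every component of the
complement of $\gamma$ and the two stems touches a hole. \qed

For the remaining curves the independence will follow from Theorem~\ref{main}.

Let $\cal U$ be the set of $u$ such that $(b_-,u)$ is a corner of some
triangulation. For such $u$ write $P(u)=X_0=D(b_-,u)+A_b$. Dehn twists along
$\gamma$ show that $\cal U$ accumulates at both $\gamma_+$ and $\gamma_-$. By
{\bf P.4},
\begin{equation}\label{flow}
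e^{X_j}[e^{itP(u)}\psi]\le e^{4\pi\hbar|t|}\,e^{X_j}[\psi].
\end{equation}
Convergence of self-adjoint operators will always mean strong resolvent
convergence. It is equivalent to strong convergence of their unitary groups.

\begin{prop}\label{twist}
For each value of $l$, we have $P(u)\to\pm\ell_\gamma/2$ as $u\to\gamma_\pm$ in
$\cal U$. The operator $\ell_\gamma$ has no kernel.
\end{prop}

\noindent{\bf Proof.} By Lemma~\ref{chain}, $L(b_-,v)$ increases with $v$ on the
set of all ends in $(\gamma_-,\gamma_+)$ compatible with $b$. It is bounded by
$L$. By monotone convergence of forms~\cite{Si}, the operators
$e^{P(u)}=L(b_-,u)$ increase to an injective self-adjoint operator $e^{P_+}$ as
$u\to\gamma_+$. Hence $P(u)\to P_+$.

Write
$$
L=2\cosh P(u)\dotplus\varepsilon_u,\qquad \varepsilon_u=L(u,gu).
$$
If $L[\psi]<\infty$, then
$\varepsilon_u[\psi]=L(b_-,gu)[\psi]-L(b_-,u)[\psi]\to0$. Let $f(x)=e^{-x^2}$.
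Expanding $f$ in a Fourier integral and using (\ref{flow}), we get
$\varepsilon_u[f(P(u))\psi]\le C\varepsilon_u[\psi]\to0$. So for $\chi$ in the
domain of $L$,
$$
\langle f(P(u))\psi,L\chi\rangle-\langle(2f\cosh)(P(u))\psi,\chi\rangle\to0 .
$$
Therefore $f(P_+)L\chi=(2f\cosh)(P_+)\chi$. This means $L\subset2\cosh P_+$, and
the two self-adjoint operators coincide. Thus $|P_+|=\ell_\gamma/2$. In the same
way, $e^{-P(u)}=L(gu,b_+)$ increases to an operator $e^{P_-}$ as $u\to\gamma_-$,
and $|P_-|=\ell_\gamma/2$.

It remains to find the signs. From $e^{-P(u)}\le e^{P_-}\le e^{\ell_\gamma/2}$ we
get
$$
e^{-\ell_\gamma/2}\le e^{P(u)}\le e^{P_+}.
$$
Let $\psi$ lie in the spectral subspace of $P_+$ for an interval $[-R,0]$. The
two outer forms agree on $\psi$, so $L(b_-,u)[\psi]$ is constant on $\cal U$. By
monotonicity $\varepsilon_u[\psi]=0$, and so $\psi=0$. Hence $P_+=\ell_\gamma/2$,
and this operator has no kernel. The same argument applies to $P_-$. \qed

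Now fix a simple geodesic ray from $p$ that does not end in a cusp, and let it
lift to the vertical line over $0$. Let $\eta$ be an initial part of the ray. Let
$c$ be a geodesic multicurve which avoids the endpoint of $\eta$ and all of whose
components cross $\eta$. Multiple components are treated as parallel copies.
Number the crossings $x_1,\dots,x_N$, starting from $p$. For each component we
use the stem that runs along $\eta$ to its first crossing.

Cut $c$ at $x_1,\dots,x_k$, and join the endpoints of the $k$ resulting segments
to $p$ along the two banks of $\eta$. This gives a family ${\cal A}_k$ of $k$
compatible loops, counted with multiplicity. None of them is trivial. Indeed, a
lift of $c$ cannot cross the vertical lines over two different integers, since it
would then cross its own translate.

The two segments issuing from $x_k$ give two ends $u_k<0<v_k$. They are adjacent
around the tip of the slit from $p$ to $x_k$. Hence the interval $J_k=(u_k,v_k)$
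contains no end of ${\cal A}_k$. In particular $v_k\le u_k+1$, and all the ends
of ${\cal A}_k$ in $(0,1)$ lie in $[v_k,u_k+1]$. There are two kinds of
crossings.

\begin{itemize}
\item Suppose $x_k$ is not the first crossing of its component. Then
${\cal A}_{k-1}$ is obtained by replacing the loops $\infty u_k$ and $\infty v_k$
by their concatenation $u_kv_k$. The new loop passes around the tip of the slit,
so it is compatible with ${\cal A}_k$. Hence $J_k$ is a corner of any
triangulation containing ${\cal A}_k\cup{\cal A}_{k-1}$. Put $D_k=D(J_k)$.

\item Suppose $x_k$ is the first crossing of a component $\gamma$. Then
$J_k=(b_-,b_+)$, and ${\cal A}_{k-1}$ is obtained by deleting $b$. Put
$D_k=\ell_\gamma/2-A_b$.
\end{itemize}

In both cases $J_k\subset J_{k-1}$ for $k>1$, and the four ends are compatible.
Together with (\ref{hL}) this gives
\begin{equation}\label{nest}
h(J_N)\le\dots\le h(J_1),\qquad \tfrac12h(J_k)\le e^{D_k}\le h(J_k).
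\end{equation}

\begin{theorem}\label{product}
Put $B_k=\sum_{\alpha\in{\cal A}_k}A_\alpha$. Then
\begin{equation}\label{prod}
E_c(t):=\prod_{\gamma\subset c}e^{it\ell_\gamma/2}
=e^{itB_N}\,e^{itD_N}\cdots e^{itD_1}.
\end{equation}
The components are ordered from right to left by their first crossings.
\end{theorem}

\noindent{\bf Proof.} Consider a crossing of the first kind. Let
$\sigma',\sigma''\subset(0,1)$ be the other two corners of the triangle of $J_k$.
By (\ref{A}), the loops $\infty u_k$, $\infty v_k$ and $u_kv_k$ have the
operators
$$
-\tfrac12\bigl(D_k+D(\sigma')\bigr),\qquad
\tfrac12\bigl(l-D_k-D(\sigma'')\bigr),\qquad
\tfrac12\bigl(l-D(\sigma')-D(\sigma'')\bigr).
$$
Hence $B_{k-1}=B_k+D_k$. The two summands are linear in one triangulation, and
they commute by {\bf P.5}. So $e^{itB_k}e^{itD_k}=e^{itB_{k-1}}$.

For a crossing of the second kind, $B_k=B_{k-1}+A_b$. By {\bf P.5}, each
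$A_\alpha$ with $\alpha\in{\cal A}_k$ commutes with all the $X_j$ and with
$D(\sigma_0)$. It therefore commutes with $\ell_\gamma$ and with
$A_b=X_0-D(\sigma_0)$. So $e^{itB_k}e^{itD_k}=e^{it\ell_\gamma/2}e^{itB_{k-1}}$.
Since $B_0=0$, the formula follows. \qed

\section{Quantization of laminations}

We can now state the main result. The intersection number is denoted by
$i(\cdot,\cdot)$.

\begin{theorem}\label{main}
Let $\hbar>0$ and $l_1,\dots,l_s\in\RR$. The operators $\ell_\gamma$ do not
depend on the stems. The map $t\gamma\mapsto t\ell_\gamma$ extends uniquely to a
continuous map $\lambda\mapsto\ell_\lambda$ from $\ML$ to the self-adjoint
operators in $H$. The extension has the following properties.

\noindent{\bf 1.} $\ell_{t\lambda}=t\ell_\lambda$ for $t\ge0$, and
$\rho(f)\ell_\lambda\rho(f)^{-1}=\ell_{f\lambda}$.

\noindent{\bf 2.} If $i(\lambda,\lambda')=0$, then $\ell_\lambda$ and
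$\ell_{\lambda'}$ commute strongly, and
$\ell_{\lambda+\lambda'}=\ell_\lambda+\ell_{\lambda'}$.

\noindent{\bf 3.} For $\lambda\ne0$, the operator $\ell_\lambda$ is positive and
has no kernel.

\noindent{\bf 4.} The identification $Z_e^{1/\hbar}=Z_e^\hbar/\hbar$ of
\cite{CF} gives $\ell_\lambda^{1/\hbar}=\ell_\lambda^\hbar/\hbar$.
\end{theorem}

We list some consequences before giving the proof. Fix a triangulation and put
$|\lambda|=\sum_ei(\lambda,e)$.

\begin{corollary}
{\bf C.1}. If $T_\gamma$ is a Dehn twist, then
$$
n^{-1}\rho(T_\gamma)^n\,\ell_\lambda\,\rho(T_\gamma)^{-n}\to i(\lambda,\gamma)\,\ell_\gamma .
$$
In particular, $\ell_\lambda$ determines $\lambda$.

\noindent{\bf C.2}. Simple closed curves $\gamma_n$ converge in Thurston's sphere
of projective laminations if and only if the operators
$\ell_{\gamma_n}/|\gamma_n|$ converge. The closure of the set of all
$\ell_\gamma/|\gamma|$ is homeomorphic to this sphere.

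\noindent{\bf C.3}. For every unit vector $\psi\in H$ and every $\epsilon>0$
there is a constant $C$ with the following property. For each $\lambda\ne0$, a
measurement of $\ell_\lambda$ in the state $\psi$ gives a value in
$[\,|\lambda|/C,\,C|\lambda|\,]$ with probability at least $1-\epsilon$.

\noindent{\bf C.4}. Let $f$ be pseudo-Anosov, with $f\lambda=K\lambda$, where
$K>1$ and $\lambda\ne0$. For every simple closed curve $\gamma$ there is $a>0$
such that
$$
K^{-n}\rho(f)^n\,\ell_\gamma\,\rho(f)^{-n}\to a\,\ell_\lambda .
$$
Hence $n^{-1}\log\ell_{f^n\gamma}\to\log K$ in probability in every state. The
spectral subspaces of $\ell_\lambda$ for the intervals $[K^j,K^{j+1})$ span $H$,
and $\rho(f)$ shifts them by one step.
\end{corollary}

\noindent{\bf Remarks.}

{\bf 1.} The proof gives a formula for the quantum earthquake. It is the limit of
(\ref{prod}), that is, a Weyl operator times an ordered exponential along $\eta$
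with respect to the transverse measure of $\lambda$.

{\bf 2.} No semiclassical limit is taken in {\bf C.4}. The stretch factor is the
same for all $\hbar$.

{\bf 3.} The argument needs a hole, as does the construction of \cite{CF}. It
gives no result for closed surfaces. We also do not determine the spectral type
of $\ell_\lambda$ for general $\lambda$.

\subsection{Properties of the operators $D_k$}

\begin{prop}\label{uniform}
Let $\Gamma$ be a triangulation and $\psi\in{\cal G}_\Gamma$. There is a constant
$C$ such that, for every multicurve with ${\cal A}_N\subset\Gamma$ and all
$0\le j<k\le N$,
$$
\|e^{itD_k}\cdots e^{itD_{j+1}}\psi-\psi\|_\infty\le C\,(k-j)\,|t| .
$$
\end{prop}

\noindent{\bf Proof.} Let $\sigma\subset J_N$ be the corner of $\Gamma$ that
contains $0$. By (\ref{nest}),
$$
e^{D_k}\le h(J_k),\qquad e^{-D_k}\le2e^{-D(\sigma)} .
$$
Pass to the densities in $\psi$, and use {\bf P.6} for $J_k\subset(-1,1)$. It
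follows that the essential suprema $\|e^{\pm D_k/2}\psi\|_\infty$ are bounded
independently of $c$ and $k$.

The function $x/(2\cosh(x/2))$ is the Fourier transform of an integrable function
$r$. Thus
$$
D_k\psi=\int r(\theta)\,e^{i\theta D_k}\bigl(e^{D_k/2}+e^{-D_k/2}\bigr)\psi\,d\theta .
$$
The operators $e^{i\theta D_k}$ preserve the supremum norm, so
$\|D_k\psi\|_\infty\le C$. Therefore $\|e^{itD_k}\psi-\psi\|_\infty\le C|t|$. For
a product of isometries these errors add. \qed

\subsection{Proof of Theorem \ref{main} and its corollaries.}

Let $c_n$ be multicurves and $t_n>0$, with $t_nc_n\to\lambda\ne0$. Choose a
minimal filling lamination $\mu$ that crosses $\lambda$. One of the two invariant
laminations of any pseudo-Anosov class will do. As our ray we take a geodesic
from $p$ to a vertex of the region of $S\setminus\mu$ that contains $p$. This ray
is simple and accumulates on $\mu$.

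Fix $t$ and put $\tau_n=tt_n$. We first prove that
\begin{equation}\label{claim}
E_{c_n}(\tau_n)\ \mbox{ converges strongly on }{\cal E}.
\end{equation}
For an interval $I\subset\eta$, let $\Pi_n(I)$ be the part of the product
(\ref{prod}) for $E_{c_n}(\tau_n)$ that comes from the crossings in $I$. The set
$\Lambda=\eta\cap{\rm supp}\,\lambda$ is compact and totally disconnected. We
always take the endpoints of $\eta$ and of $I$ outside ${\rm supp}\,\lambda$.
Then $t_n\#(c_n\cap I)\to\lambda(I)$.

Call a point of $\Lambda$ {\em special} if it is the first crossing of $\eta$
with a component of $\lambda$. There are finitely many special points. So
(\ref{claim}) reduces to the following statements.

\medskip
{\bf S.1} If $\eta$ is long enough, then for large $n$ the loops of ${\cal A}_N$
belong to a fixed finite set, and $e^{i\tau_nB_N}$ converges.

{\bf S.2} $\Pi_n(I)$ converges if $I$ contains no special point.

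{\bf S.3} $\Pi_n(I)$ converges if $I$ is a small interval around the special
point of a component that is not a closed leaf.

{\bf S.4} $\Pi_n(I)$ converges if $I$ is a small interval around the special
point of a closed leaf.
\medskip

We shall use repeatedly that a limit of strands of $c_n$ cannot cross $\lambda$.
This holds because $c_n$ is simple and approximates every leaf of $\lambda$.

\medskip
{\bf Proof of S.1.} The limit points of the unit tangent vectors of the $c_n$
form a compact set. The half-geodesic issuing from such a vector accumulates on a
minimal lamination that does not cross $\lambda$. This lamination is not $\mu$,
so it crosses $\mu$. Hence the half-geodesic crosses our ray. By compactness
there are $\eta$ and $R$ such that, for large $n$, every segment of $c_n$ of
length $R$ crosses $\eta$. So only finitely many loops occur in ${\cal A}_N$.

Near each point of $\Lambda$, the loop given by the first return to $\eta$ in
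either direction is constant for large $n$. Hence $t_n$ times the multiplicity of
each loop converges. Split the sequence into finitely many subsequences, with
${\cal A}_N$ contained in a fixed triangulation along each. On each of them
$t_nB_N$ is a linear operator with convergent coefficients, and the limit is the
same. \qed

Apply Proposition~\ref{uniform} to each of these subsequences. Since
${\cal G}_\Gamma$ is dense in $\cal E$, for every $\psi\in{\cal E}$ we obtain
\begin{equation}\label{small}
\|\Pi_n(I)\psi-\psi\|_\infty\to0\quad\mbox{as }\ t_n\#(c_n\cap I)\to0,
\quad\mbox{uniformly in $n$ and $I$.}
\end{equation}

{\bf Proof of S.2.} Let $x\in\Lambda$ be a point that is not special. Both
half-leaves through $x$ are dense in their component, so they return to $\eta$
closer to $p$ than $x$. Until then they cross $\eta$ only strictly beyond $x$.
For large $n$, the strands of $c_n$ through points near $x$ behave in the same
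way. So all these crossings are of the first kind and have the same corner $J$.

By compactness, $I$ splits into finitely many intervals $I'$, each of which
either misses $\Lambda$ or has a constant corner $J$. In the first case
$\Pi_n(I')\to1$ by (\ref{small}). In the second case
$\Pi_n(I')\to e^{it\lambda(I')D(J)}$. \qed

{\bf Proof of S.3.} For small $I$, the special point is the first point of
$\Lambda$ in $I$. It is not an atom. So we can write $I=I'\cup I''$, where the
initial part $I'$ contains this point and has arbitrarily small measure. Then
$\Pi_n(I)\psi=\Pi_n(I'')\Pi_n(I')\psi$. By (\ref{small}) this is arbitrarily
close to $\Pi_n(I'')\psi$ for large $n$, and the latter converges by {\bf S.2}.
So $\Pi_n(I)\psi$ is a Cauchy sequence. \qed

{\bf Proof of S.4.} Let $x_*$ be the special point of a closed leaf $\gamma$ of
weight $w$. It is isolated in $\Lambda$. We use the notation of Sec.~3 for
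$\gamma$ and its stem along $\eta$. By (\ref{small}), we may replace $I$ by
intervals $I_n$ that shrink to $x_*$ so slowly that $t_n\#(c_n\cap I_n)\to w$.
The strands of $c_n$ through $I_n$ follow $\gamma$ closely for $r_n$ turns in
both directions, where $r_n\to\infty$.

Consider a crossing $x_k\in I_n$. If its strand is a copy of $\gamma$, then
$D_k=\ell_\gamma/2-A_b$. Otherwise the strand is simple and does not close after
one turn, so its successive returns near $x_*$ move monotonically along $\eta$.
Its other crossings during these turns lie beyond $I_n$.

Suppose that the returns approach $p$ as we go to the left. Then $u_k=b_-$. The
segment going to the right crosses the geodesic $g^{r_n}(\infty0)$ before it
ends. Lifts of the ray do not cross each other, so $v_k$ lies between $g^{r_n}0$
and $g^{r_n}\infty$. Thus $D_k=P(v_k)-A_b$, with $v_k$ close to $\gamma_+$. In
the opposite case $v_k=b_+$ and $D_k=-P(g^{-1}u_k)-A_b$, with $u_k$ close to
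$\gamma_-$.

In all cases $D_k=Q_k-A_b$, where $Q_k$ commutes with $A_b$ and
$2\cosh Q_k\le L$. By Proposition~\ref{twist}, $Q_k\to\ell_\gamma/2$ for any
choice of $k=k(n)$. It remains to show that
\begin{equation}\label{Q}
\prod_ke^{i\tau_nQ_k}\to e^{itw\ell_\gamma/2}.
\end{equation}
Both sides commute with $e^{i\theta A_b}$, which identifies the different values
of $l$ by a continuous family of unitaries. So it suffices to prove (\ref{Q}) in
$H$, for one value of $l$.

Take operators $P_n=P(u)$ with $u=u(n)\to\gamma_+$, and a vector with
$L[\psi]<\infty$. Put $\psi_n(\theta)=e^{i\theta P_n}\psi$. For bounded $\theta$,
these vectors converge uniformly to $\psi(\theta)=e^{i\theta\ell_\gamma/2}\psi$.
By (\ref{flow}), $L[\psi_n(\theta)]$ is bounded, and hence so is
$(\cosh Q_k)[\psi_n(\theta)]$. We may therefore replace $Q_k$ by a bounded
continuous truncation, with a uniformly small error in $Q_k\psi_n(\theta)$. It
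follows that $Q_k\psi_n(\theta)\to\frac12\ell_\gamma\psi(\theta)$, uniformly in
$k$ and in bounded $\theta$. The same is true of $P_n\psi_n(\theta)$.

Put $\theta_n=\tau_n\#(c_n\cap I_n)$, so that $\theta_n\to tw$. Duhamel's
formula, applied to each factor, gives
$$
\Bigl\|\prod_ke^{i\tau_nQ_k}\psi-\psi_n(\theta_n)\Bigr\|\le
|\theta_n|\sup_{k,\ |\theta|\le|\theta_n|}\|(Q_k-P_n)\psi_n(\theta)\|\to0 .
$$
This proves (\ref{Q}), and with it (\ref{claim}). \qed

{\bf Construction of $\ell_\lambda$.} Apply (\ref{claim}) to accessible curves
with $t_n\gamma_n\to\lambda$. For every $l$, the groups
$e^{itt_n\ell_{\gamma_n}/2}$ converge strongly in $H$. The limit is a measurable
one-parameter unitary group, so it equals $e^{it\ell_\lambda/2}$ for a
self-adjoint operator $\ell_\lambda$. This operator is nonnegative, being a limit
of nonnegative ones. Interlacing two sequences shows that the limit in
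(\ref{claim}) is the same for all multicurves tending to $\lambda$. By
Lemma~\ref{stem}, it depends neither on the ray nor on~$p$.

Put $\ell_0=0$. If $t_n\gamma_n\to0$, then $t_n\ell_{\gamma_n}\to0$, because
every subsequence of $\ell_{\gamma_n}/|\gamma_n|$ has a convergent subsequence.
Thus our map, given on a dense subset of $\ML$, has a limit at every point.
Strong resolvent convergence is metrizable, so the extension is continuous.
Property {\bf 1} holds for accessible curves by definition, and property {\bf 4}
holds for them by Proposition~\ref{twist}. Both extend by continuity.

Now take a constant sequence $c_n=c$. If $c=\gamma$, the operator (\ref{L}) for
the stem along $\eta$ equals the value of the extension at $\gamma$. The
stabilizer of $\gamma$ in the mapping class group acts transitively on the stems
from $p$ to a given side. So for a curve that is not accessible, every stem
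arises from a suitable choice of $p$, $\mu$ and the ray. This proves the
independence of the stem.

If $c$ has two components, the product $E_c(t)$ is a one-parameter group. This
forces its two factors to commute for all values of their parameters. Property
{\bf 2} for multicurves now follows from (\ref{prod}).

In general, if $i(\lambda,\lambda')=0$, both measures are sums of closed leaves
and of ergodic measures on disjoint minimal laminations. Lenzhen and
Masur~\cite{LM} proved that the ergodic measures of a minimal lamination are
simultaneous limits of pairwise disjoint weighted simple closed curves. We apply
this in the subsurface filled by each minimal lamination. Property {\bf 2}
follows by continuity.

\medskip
{\bf Proof of property 3.} By property {\bf 2} and Proposition~\ref{twist}, we
may assume that $\lambda$ is minimal and is not a closed leaf. Choose the $c_n$
in shrinking train track neighbourhoods of $\lambda$, so that they converge to
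its support in the Hausdorff sense. Pass to a subsequence with ${\cal A}_N$ in a
fixed triangulation $\Gamma$, and let $\psi\in{\cal G}_\Gamma$.

Let $\eta'$ be an initial part of $\eta$ of measure $w>0$. The return lengths of
$c_n$ to $\eta'$ are bounded for large $n$, so Theorem~\ref{product} and
{\bf S.1} apply to $\eta'$. The limit of the first factor is $e^{itwQ}$, where
$Q$ is a convex combination of the operators $A_\alpha$ over the first return
loops of $\lambda$ to $\eta'$. Proposition~\ref{uniform}, applied with the whole
of $\eta$, gives
$$
\|e^{it\ell_\lambda/2w}\psi-e^{itQ}\psi\|_\infty\le C|t|,
$$
where $C$ does not depend on $\eta'$. For $f(x)=e^{-\delta^2x^2}$ we deduce
\begin{equation}\label{f}
\|f(\ell_\lambda/2w)\psi-f(Q)\psi\|_\infty\le2C\delta .
\end{equation}

Let $w\to0$. Since $\lambda$ has no closed leaves, the lengths of its return
segments tend to infinity. Such a segment avoids a fixed horoball neighbourhood
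of $p$, and its endpoints lie at a bounded distance from it. So its length is
bounded in terms of its loop. Hence the loops leave every finite set. By
{\bf P.7} and Lemma~\ref{sum}(i), $e^{-Q}[\psi]\to0$. Therefore both $f(Q)\psi$
and $Qf(Q)\psi$ tend to zero in $\widehat H$.

We have $[Q,l]=-4\pi i\hbar$, so a family of unitary operators in $H$ conjugates
$Q$ to $-4\pi i\hbar\,\partial_l$. The Sobolev inequality on the line now gives
$\|f(Q)\psi\|_\infty\to0$. By (\ref{f}), for every $l$ the projection of
$\psi(l)$ to the kernel of $\ell_\lambda$ has norm at most $2C\delta$. Here
$\delta$ is arbitrary, and the vectors $\psi(l)$ are dense in $H$. So the kernel
is zero. \qed

{\bf Proof of the corollaries.} The limit in {\bf C.1} follows from
$n^{-1}T_\gamma^n\lambda\to i(\lambda,\gamma)\gamma$, by continuity and
equivariance. The numbers $i(\lambda,\gamma)$ determine $\lambda$. So
$\lambda\mapsto\ell_\lambda$ is continuous and injective on the compact sphere
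$|\lambda|=1$, which gives {\bf C.2}.

By property {\bf 3}, the spectral measures of $\ell_\lambda$ in the state $\psi$,
for $|\lambda|=1$, form a weakly compact family of probability measures on
$(0,\infty)$. Such a family is tight, and this is {\bf C.3}.

Finally, $K^{-n}f^n\gamma\to a\lambda$ with $a>0$, and
$\rho(f)\ell_\lambda\rho(f)^{-1}=K\ell_\lambda$. Since $\ell_\lambda$ has no
kernel, {\bf C.4} follows. \qed

\end{document}
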